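\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{\,{\rm e}^{#1}\,}
\newcommand{\ii}{{\rm i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\caD}{{\mathcal D}}
\newcommand{\caM}{{\mathcal M}}
\newcommand{\caN}{{\mathcal N}}
\newcommand{\caO}{{\mathcal O}}
\newcommand{\caP}{{\mathcal P}}
\newcommand{\sfL}{{\mathsf L}}
\newcommand{\sfR}{{\mathsf R}}

\begin{document}

\title{The Spectral Gap of Two-Leg Heisenberg Ladders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-leg antiferromagnetic Heisenberg ladder is shown to have a unique ground state and a spectral gap that is uniform in its length. This holds for every spin and for arbitrarily weak rung couplings. It extends to unfrustrated bilayer strips of any width, with or without translation invariance. The proof rests on a bound on correlations in two-dimensional systems with SU(2) symmetry, applied in space and imaginary time, and on correlation inequalities for Heisenberg models that follow from the Lee--Yang theorem.
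\end{abstract}

\maketitle

\section{Introduction}

In two dimensions, a continuous symmetry forces correlations to decay. McBryan and Spencer \cite{MS} obtained a power-law bound for classical spins, and quantum versions are due to Koma and Tasaki \cite{KT} and to Fr\"ohlich and Ueltschi \cite{FU}. These bounds use rotations about a single axis. If the symmetry group is \textit{non-abelian}, a mass should be generated, as predicted by Polyakov \cite{Pol} and recently proved for the classical $O(n)$ models \cite{OA1,DHY}. Haldane \cite{Hal} realized that the same effect can open a gap above the ground state of a one-dimensional quantum antiferromagnet, with imaginary time as the second dimension. Here the symmetry cannot be the whole story, since chains of half-odd-integer spins do not have a unique gapped ground state \cite{LSM,AL}.

In this paper we prove that the two-leg Heisenberg ladder is gapped for \textit{every} spin and \textit{all} antiferromagnetic couplings (Sect.\ \ref{sec gap}). The proof has three parts: (i) correlation inequalities for unfrustrated Heisenberg models, which show that a sufficiently fast power-law decay of the two-point function implies a gap (Sect.\ \ref{sec ineq}); (ii) decay faster than any power for a general class of two-dimensional states with SU(2) symmetry (Sect.\ \ref{sec decay}); and (iii) a short-time expansion, which turns the imaginary-time evolution of the ladder into a state of this class (Sect.\ \ref{sec exp}). The difference between a ladder and a single chain enters in (iii).

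\section{Spectral gap of Heisenberg ladders}
\label{sec gap}

The gap of the spin-$\frac12$ ladder was found numerically in \cite{DRS}, and Barnes, Dagotto, Riera, and Swanson \cite{BDRS} proposed that it opens as soon as the rung coupling is positive. This is supported by bosonization \cite{SNT} and, for general spin, by Haldane's mapping to the nonlinear sigma model \cite{Sen}; see \cite{DR} for a review that includes experiments. Perturbation theory gives a proof when the rungs are much stronger than the legs; see e.g.\ \cite{Yar}. Beyond this regime, gaps of isotropic antiferromagnets have been established for models with explicit ground states \cite{AKLT} and, very recently, for the spin-1 Heisenberg chain \cite{OA2}. The method of \cite{OA2}, which is extended in \cite{Gro}, starts from numerical bounds on finite systems that must be verified for each Hamiltonian. Our argument needs no such input.

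Let $\Lambda$ be a finite set that is the disjoint union of nonempty ``columns'' $\Lambda_1,\dots,\Lambda_L$, each with at most $W$ sites. Let $\Lambda'=\{x':x\in\Lambda\}$ be a second copy of $\Lambda$; we assign $x'$ to the same column as $x$. Each site of $\Lambda\cup\Lambda'$ carries a spin $\vec S_x=(S^1_x,S^2_x,S^3_x)$ of size $S\in\{\frac12,1,\frac32,\dots\}$. The Hamiltonian is
\begin{equation}
\label{def H}
H=\sum_{\{x,y\}\subset\Lambda}J_{xy}\bigl(\vec S_x\cdot\vec S_y+\vec S_{x'}\cdot\vec S_{y'}\bigr)+\sum_{x\in\Lambda}K_x\,\vec S_x\cdot\vec S_{x'},
\end{equation}
so that positive couplings are antiferromagnetic. We assume that $J_{xy}=0$ unless $x$ and $y$ are distinct sites in the same column or in adjacent columns, and that
\begin{equation}
\label{couplings}
|J_{xy}|\leq J,\qquad 0<K\leq K_x\leq J.
\end{equation}
We call $H$ \textit{unfrustrated} if there are signs $\eta_x=\pm1$ such that $\eta_x\eta_yJ_{xy}\leq0$ for all $x,y$.

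The usual ladder with open ends corresponds to $W=1$; it is unfrustrated whatever the signs of the $J_{xy}$. The antiferromagnetic ladder of even length with periodic boundary conditions is obtained with $W=2$, by folding the ring. Further examples are the four-leg tube and the square-lattice bilayer on a strip of width $W$.

\begin{theorem}
\label{thm gap}
For all $S,W,J,K$, there exists $\Delta>0$ with the following property. If the Hamiltonian \eqref{def H} satisfies \eqref{couplings} and is unfrustrated, then its lowest eigenvalue $E_0$ is simple, and all other eigenvalues are at least $E_0+\Delta$. The constant $\Delta$ does not depend on $L$.
\end{theorem}

By the exponential clustering theorem \cite{HK,NS}, all truncated correlations of local observables in the ground state decay exponentially, uniformly in $L$. Since the $J_{xy}$ can be scaled to zero without violating the hypotheses, the theorem also shows that the gap stays open between weak and strong rung coupling.

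The equality of the couplings on the two legs matters, as ladders with staggered dimerization are believed to have critical lines \cite{MSS}. Frustration matters too, as it can produce two competing dimerized states \cite{LRL}. The next theorem shows that \textit{spin} correlations decay rapidly even then. Let $\langle\cdot\rangle_0$ denote the normalized trace over the space of ground states.

\begin{theorem}
\label{thm ladder decay}
For all $S,W,J,K$, there exist $\tau>0$ and constants $C_p$, $p\geq1$, such that the following holds for every Hamiltonian \eqref{def H} that satisfies \eqref{couplings}. If $x,y\in\Lambda\cup\Lambda'$ belong to the columns $i,i'$, and $m\geq0$ is an integer, then
\[
\bigl|\bigl\langle S^3_x\e{-m\tau(H-E_0)}S^3_y\bigr\rangle_0\bigr|\leq C_p\,\bigl(1+m+|i-i'|\bigr)^{-p}.
\]
\end{theorem}

Theorem \ref{thm gap} is deduced from Theorem \ref{thm ladder decay} at the end of Section \ref{sec ineq}, and the latter is proved at the end of Section \ref{sec exp}. We do not obtain a realistic value for $\Delta$. Single chains of integer spin are not covered. Neither are planar ladders with $4,6,\dots$ legs, which correspond to $K_x=0$ at some sites.

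\section{Correlation inequalities for unfrustrated Heisenberg models}
\label{sec ineq}

For Ising-type ferromagnets, Simon proved that the two-point function controls the mass gap \cite{Sim1}, and that it decays exponentially as soon as it decays like a sufficiently large power \cite{Sim2}. A derivation of the second fact from Ward identities is due to Aizenman and Simon \cite{AS}. We prove counterparts of both statements for quantum Heisenberg models. Our tool is the Lee--Yang theorem of Asano \cite{Asa} and of Suzuki and Fisher \cite{SF}. The idea of extracting correlation inequalities from the Lee--Yang property goes back to Newman \cite{New}; see also \cite{WBGL} for its relation to spectral gaps of quantum systems.

In this section, $V$ is a finite set with a spin $S$ at each site, and
\begin{equation}
H=\sum_{\{x,y\}\subset V}J_{xy}\,\vec S_x\cdot\vec S_y+{\rm const},
\end{equation}
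where the constant is such that the lowest eigenvalue is 0. We assume that the graph of nonzero couplings is connected, and that there are signs $\eta_x$ with $\eta_x\eta_yJ_{xy}\leq0$ and $\sum_x\eta_x=0$.

We call \textit{sector} $k$ the eigenspace of $\sum_xS^3_x$ with eigenvalue $k$. If the spins with $\eta_x=-1$ are rotated by $\pi$ about the third axis, the off-diagonal elements of $H$ in the standard basis become nonpositive. The following consequences are due to Lieb and Mattis \cite{LM}. In each sector, the lowest eigenvalue is simple, and the components of its eigenvector are strictly positive after the rotation. The ground state $\psi$ is unique and it is a singlet. The lowest eigenvector $\psi_1$ in sector 1 has total spin 1. We define
\begin{equation}
G_{xy}(t)=\eta_x\eta_y\,\bigl\langle\psi,S^3_x\e{-tH}S^3_y\,\psi\bigr\rangle .
\end{equation}

\begin{theorem}
\label{thm ineq}
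Under the assumptions above, we have:
\begin{itemize}
\item[(a)] $G_{xy}(t)\geq0$ and, for all $x,y\in V$ and $s,t\geq0$,
\[
\sqrt{G_{xy}(s+t)}\leq\sqrt2\,\sum_{u\in V}\sqrt{G_{xu}(s)}\,\sqrt{G_{uy}(t)}.
\]
\item[(b)] The smallest nonzero eigenvalue $E_1$ of $H$ is the energy of $\psi_1$, and
\[
E_1=-\lim_{t\to\infty}\tfrac1t\log G_{xx}(t)\qquad\text{for all }x\in V.
\]
\end{itemize}
\end{theorem}

It is convenient to view a spin $S$ as the symmetric subspace of $2S$ spins $\frac12$. Then $H$ is the restriction of a spin-$\frac12$ Hamiltonian $\hat H$ that satisfies the same assumptions. By uniqueness and positivity, the lowest eigenvectors of $\hat H$ in sectors 0 and 1 are invariant under permutations within each site. They are therefore equal to $\psi$ and $\psi_1$.

\begin{lemma}
\label{lem LY}
The following polynomials do not vanish when all their variables have positive real parts.
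\begin{itemize}
\item[(a)] For $x_1,x_2,x_3\in V$, real $\theta_k$, $\vec n_k=(\ii\cos\theta_k,\ii\sin\theta_k,1)$, and $\Sigma_k=\eta_{x_k}\vec n_k\cdot\vec S_{x_k}$,
\[
F(\lambda)=\bigl\langle\psi,(1+\lambda_1\Sigma_1)\e{-sH}(1+\lambda_2\Sigma_2)\e{-tH}(1+\lambda_3\Sigma_3)\,\psi\bigr\rangle .
\]
\item[(b)] For $S=\frac12$ and $D(\lambda)=\prod_{x\in V}(1+\lambda_x\eta_xS^3_x)$,
\[
F_t(\lambda,\lambda')=\bigl\langle\psi,D(\lambda)\e{-tH}D(\lambda')\,\psi\bigr\rangle .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We follow Asano's method and work with spins $\frac12$, whose Pauli matrices are denoted $\vec\sigma_x$. Let $|I\rangle$ be the basis vector with $\sigma^3_x=-\eta_x$ for $x\in I$ and $\sigma^3_x=\eta_x$ otherwise. We call $M$ a \textit{Lee--Yang operator} if the polynomial
\[
\sum_{I,I'}\langle I'|M|I\rangle\prod_{x\in I}z_x\prod_{x\in I'}z'_x
\]
has no zero in the open unit polydisc. If $\alpha+\beta z+\gamma z'+\delta zz'$ has no zero for $|z|,|z'|<1$, then $\alpha+\delta u$ has none for $|u|<1$; this is the Asano contraction. We apply it to each index that is summed over in a product or a trace, let $u\nearrow1$, and use the theorem of Hurwitz. This gives two rules. First, products and limits of Lee--Yang operators are Lee--Yang operators, unless they are zero. Second, if Lee--Yang operators depend holomorphically on a parameter in a connected open set, the trace of their product vanishes either nowhere or everywhere.

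For $\epsilon>0$, the polynomial of $\e{-\epsilon J_{12}\vec S_1\cdot\vec S_2}$ is proportional to
\[
(1+z_1z_1')(1+z_2z_2')+\kappa\times\begin{cases}(1+z_1z_2')(1+z_2z_1')&\text{if }\eta_1=\eta_2,\\(1-z_1z_2)(1-z_1'z_2')&\text{if }\eta_1\neq\eta_2,\end{cases}
\]
with $\kappa\geq0$. The quotient of the two products is the cross-ratio $\frac{(p_1-q_1)(p_2-q_2)}{(p_1-q_2)(p_2-q_1)}$, where $p_1=z_1$, $q_1=-1/z_1'$, and $(p_2,q_2)$ equals $(z_2,-1/z_2')$ in the first case and $(-z_2',1/z_2)$ in the second. It is negative only if the four points lie on a circle along which the $p$'s and $q$'s alternate. This is impossible, because the unit circle separates the $p$'s from the $q$'s. By the Trotter formula, $\e{-t\hat H}$ is a Lee--Yang operator, and so is its limit $|\psi\rangle\langle\psi|$. The projection $\Pi$ on the symmetric subspaces is one as well, being the ground state projection of ferromagnetic couplings within each site.

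Let ${\rm Re}\,\lambda>0$. The polynomial of $1+\lambda\eta\sigma^3$ is $1+\lambda+(1-\lambda)zz'$, which has no zero in the bidisc. The polynomial of $1+\lambda\eta\,\vec n_k\cdot\vec\sigma$ is, for some $|\zeta|=1$,
\[
1+zz'+\lambda(1+\zeta z)(1-\bar\zeta z')=(1+\zeta z)(1-\bar\zeta z')\Bigl[\lambda+\frac12\,\frac{1-\zeta z}{1+\zeta z}+\frac12\,\frac{1+\bar\zeta z'}{1-\bar\zeta z'}\Bigr],
\]
and the bracket has positive real part. Finally, $\Pi\vec\sigma\,\Pi=\frac1S\vec S_x\Pi$ if $\vec\sigma$ is one of the constituents of $\vec S_x$. Thus $F$ and $F_t$ are traces of products of Lee--Yang operators. They are equal to 1 at the origin, so they do not vanish identically.
\end{proof}

We combine the lemma with the following fact \cite{Bra}. Let $P$ be a real polynomial that is affine in each variable, and that does not vanish when all variables have positive imaginary parts. Then
\begin{equation}
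\label{Rayleigh}
\partial_1P\,\partial_2P-P\,\partial_1\partial_2P\geq0\qquad\text{at all real points.}
\end{equation}
Indeed, if this failed for some real $y_3,y_4,\dots$, the equation $P=0$ would define a M\"obius map $y_1\mapsto y_2$ that preserves the upper half-plane. The resulting zeros would persist if $y_3,y_4,\dots$ were given small positive imaginary parts.

\begin{proof}[Proof of Theorem \ref{thm ineq}]
(a) Let $T_u=\langle\psi,S^1_x\e{-sH}S^2_u\e{-tH}S^3_y\,\psi\rangle$. This number is purely imaginary, since $S^2_u$ is imaginary and everything else is real. We use Lemma \ref{lem LY}(a) with $(x_1,x_2,x_3)=(x,u,y)$ and $\theta_k=2\pi k/3$. Then $\vec n_k\cdot\vec n_l=\frac32$ for $k\neq l$, and $\det(\vec n_1,\vec n_2,\vec n_3)=-\frac32\sqrt3$. Let $G_{12}=G_{xu}(s)$, $G_{23}=G_{uy}(t)$, and $G_{13}=G_{xy}(s+t)$. Rotation invariance gives
\[
F(-\ii y_1,-\ii y_2,-\ii y_3)=1-\tfrac32\bigl(G_{12}y_1y_2+G_{23}y_2y_3+G_{13}y_1y_3\bigr)\pm\tfrac32\sqrt3\,|T_u|\,y_1y_2y_3 .
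\]
By \eqref{Rayleigh}, we have $\frac94G_{13}G_{23}y_3^2\mp\frac32\sqrt3\,|T_u|y_3+\frac32G_{12}\geq0$ for all real $y_3$. Hence $G_{12}\geq0$, and
\begin{equation}
\label{three point}
|T_u|^2\leq2\,G_{xu}(s)\,G_{uy}(t)\,G_{xy}(s+t).
\end{equation}
The operator $\sum_uS^2_u$ commutes with $H$ and annihilates $\psi$, and its commutator with $S^3_y$ is $\ii S^1_y$. Therefore $\sum_uT_u=\ii\,\eta_x\eta_yG_{xy}(s+t)$. Together with \eqref{three point}, this proves the claim.

(b) First let $S=\frac12$. Assume that the eigenspace of $E_1$ consists of singlets, and let $(\varphi_k)$ be a real orthonormal basis of it. Let
\[
f(y)=\langle\psi,D(-\ii y)\psi\rangle,\qquad f_k(y)=\langle\varphi_k,D(-\ii y)\psi\rangle .
\]
The rotation by $\pi$ about the first axis fixes singlets and maps $D(\lambda)$ to $D(-\lambda)$. So the polynomials $f$, $f_k$, and $F_t(-\ii y,-\ii y')$ are even, and consequently real. As $t\to\infty$, we have, coefficient by coefficient,
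\[
F_t(-\ii y,-\ii y')=f(y)f(y')+\e{-tE_1}\sum_kf_k(y)f_k(y')+o(\e{-tE_1}).
\]
We apply \eqref{Rayleigh} to the variables $y_x$ and $y_x'$, at a point where $y'=y$. The terms of order 1 cancel, and those of order $\e{-tE_1}$ give
\[
-\sum_k\bigl(f\,\partial_xf_k-f_k\,\partial_xf\bigr)^2\geq0 .
\]
This holds for all $x$, so each $f_k$ is a multiple of $f$. As $f_k(0)=0$ and $f(0)=1$, we get $f_k\equiv0$. But the operators $D(\lambda)$ span all diagonal matrices, and $\psi$ has no vanishing component in sector 0. Thus $\varphi_k=0$, which is absurd.

The eigenspace of $E_1$ therefore contains a multiplet of total spin at least 1, hence a vector in sector 1. It follows that $E_1$ is the energy of $\psi_1$. For general $S$, we apply this result to $\hat H$. Finally, $2G_{xx}(t)=\langle S^+_x\psi,\e{-tH}S^+_x\psi\rangle$ with $S^+_x=S^1_x+\ii S^2_x$, and $\langle\psi_1,S^+_x\psi\rangle\neq0$ by the positivity of the components.
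\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gap}, given Theorem \ref{thm ladder decay}]
Eigenvalues are continuous in the couplings, so we can assume that the graph of nonzero couplings is connected. With $V=\Lambda\cup\Lambda'$ and $\eta_{x'}=-\eta_x$, we are in the setting of this section. Theorem \ref{thm ladder decay} with $p=4$ gives
\[
\sqrt2\sum_{u\in V}\sqrt{G_{xu}(m\tau)}\leq2W\sqrt{2C_4}\,\sum_{i\in\bbZ}(1+m+|i|)^{-2}.
\]
The right side is less than $1/{\rm e}$ for some $m$ that depends only on $S,W,J,K$. Iterating Theorem \ref{thm ineq}(a), we get $G_{xy}(km\tau)\leq S^2\e{-2k}$ for all $k$. By Theorem \ref{thm ineq}(b), the gap is at least $\Delta=2/(m\tau)$.
\end{proof}

\section{Decay of correlations due to a non-abelian symmetry}
\label{sec decay}

We now turn to two-dimensional systems. The idea of exploiting the noncommutativity of spin waves about different axes comes from the proof of Polyakov's conjecture in \cite{OA1}; see also \cite{Osh}, where decay faster than any power is obtained for the $\mathbb{RP}^2$ model. These works deal with classical Gibbs measures. We need a version of the mechanism for a vector in a Hilbert space, and we give a self-contained proof.

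The lattice is the cylinder $\bbZ\times(\bbZ/N\bbZ)$. Let $B_r(v)$ be the box of radius $r$ around $v$ in the sup-distance, and let $B_r=B_r(0)$. Each edge $e$ is oriented from $e^-$ to $e^+$, and $\nabla_ef=f(e^+)-f(e^-)$. Each site $v$ carries a finite-dimensional Hilbert space, which is one-dimensional for all but finitely many $v$. It is equipped with self-adjoint generators $q_v^1,q_v^2,q_v^3$ of a representation of SU(2), and we set $Q^a=\sum_vq^a_v$. A \textit{vector operator} is a triple $X=(X^1,X^2,X^3)$ such that
\begin{equation}
[Q^a,X^b]=\ii\sum_c\varepsilon_{abc}X^c .
\end{equation}
We write $\|X\|=\max_a\|X^a\|$. Adjoints and cross products of vector operators are vector operators, and scalar products commute with $Q$.

Let $C_0$ be a constant such that $\|q_v\|\leq C_0$. We are given vector operators $j_{e,k}$, $k\geq1$, not necessarily self-adjoint, such that
\begin{equation}
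\label{currents}
j_{e,k}\text{ is supported in }B_k(e^-),\qquad\|j_{e,k}\|\leq C_0\e{-k}.
\end{equation}
We consider a unit vector $\Omega$ that satisfies the \textit{local Ward identities}
\begin{equation}
\label{Ward}
\Bigl(\sum_vf(v)\,q^a_v+\sum_e\nabla_ef\sum_{k\geq1}j^a_{e,k}\Bigr)\Omega=0,
\end{equation}
for $a=1,2,3$ and all real functions $f$ of finite support.

\begin{theorem}
\label{thm decay}
Assume \eqref{currents} and \eqref{Ward}. For every $\epsilon\in(0,1)$, there exists $s_0=s_0(\epsilon,C_0)$ such that the following holds for all integers $s\geq s_0$, with $w=2^s$ and $N\geq10w^4$. If $X$ is a vector operator supported in $B_{w^2}$, and $Y$ is any operator supported outside $B_{w^4}$, then
\[
\bigl|\langle\Omega,X^aY\,\Omega\rangle\bigr|\leq2\epsilon^s\,\|X\|\,\|Y\| .
\]
\end{theorem}

In the rest of this section, constants $C$ depend on $C_0$ only. Let $A^a(f)$ be the operator in \eqref{Ward} with the sum over $k$ restricted to $k\leq w$. We have $A(f)=\sum_vf(v)A_v$, where $A_v$ is a vector operator supported in $B_{w+1}(v)$, and
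\begin{equation}
\label{almost}
\|A^a_v\,\Omega\|\leq C\e{-w}.
\end{equation}
If $f=1$ within distance $w+1$ of the support of an operator $Z$, then $[A^a(f),Z]=[Q^a,Z]$.

Let $r$ be a power of 2 with $w^2\leq r\leq w^4/4$. We define
\begin{equation}
\caN_r=\sum_{v\in B_{7r/2}}\sum_a(A^a_v)^*A^a_v ,
\end{equation}
and we let $P_r$ be the spectral projection of $\caN_r$ for the interval $[0,r^{-40}]$. It is supported in $B_{4r}$ and it commutes with $Q$. Let $\Psi$ be a unit vector in the range of $P_r$. For any function $\phi$ supported in $B_{7r/2}$ with $|\phi|\leq11$, we have
\begin{equation}
\label{errors}
\|A^a(\phi)\|\leq Cr^2,\qquad\|A^a(\phi)\Psi\|\leq Cr^{-18}.
\end{equation}
We use the symbol $\approx$ for identities that would be exact if the vectors $A^a(\phi)\Psi$ were zero. In each instance below, the error consists of at most $Cr^4$ terms. Each term contains one of these small vectors and at most three further factors $A^a(\phi)$ or $A^a(\phi)^*$. The error is thus at most $Cr^{-8}$.

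One may think of $A(\phi)^*\Psi$ as a state with one spin wave. The first lemma bounds the norm of a state with two spin waves, uniformly in their wavelength. This is where the dimension 2 is used.

\begin{lemma}
\label{lem two}
Let $M\geq1$, and let $\phi_1,\phi_2$ be real functions supported in a box of radius $5M$ inside $B_{7r/2}$, with $|\phi_i|\leq11$ and $|\nabla\phi_i|\leq11/M$. Then, for $a\neq b$,
\[
\|A^b(\phi_2)^*A^a(\phi_1)^*\,\Psi\|\leq C .
\]
\end{lemma}

\begin{proof}
All edges $e$ below belong to the concentric box of radius $6M$. We write $\caO$ for any operator of the form $\sum_{e,k}O_{e,k}$, where $O_{e,k}$ is supported in $B_k(e^-)$ and $\|O_{e,k}\|\leq C_pM^{-2}k^{-p}$ for all $p$. There are at most $CM^2$ edges, so $\|\caO\|\leq C$. For a function $g$ on these edges with $|g|\leq C/M$, let
\[
Y^c(g)=\sum_eg_e\sum_{k\leq w}\bigl((j^c_{e,k})^*-j^c_{e,k}\bigr).
\]
Let $\phi$ be $\phi_1$ or $\phi_2$, and let $(\phi g)_e=\phi(e^-)g_e$. We claim that, for arbitrary indices $b,c$,
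\begin{equation}
\label{calculus}
\begin{gathered}
[A^b(\phi),Y^c(g)]=\ii\sum_d\varepsilon_{bcd}\,Y^d(\phi g)+\caO,\\
[Y^b(g),Y^c(g')]=\caO,\qquad[A^b(\phi),\caO]=\caO .
\end{gathered}
\end{equation}
To see this, let $O$ be supported in $B_k(e^-)$. Then $\sum_v\phi(v)[q^b_v,O]$ has the same support, its norm is at most $Ck^2\|O\|$, and it differs from $\phi(e^-)[Q^b,O]$ by at most $Ck^3\|O\|/M$. Next, for given $k'$, the commutator of $O$ with $j_{e',k'}$, or with its adjoint, is nonzero for at most $C(k+k')^2$ edges $e'$. It is supported in $B_{k+2k'}(e^-)$, its norm is at most $C\e{-k'}\|O\|$, and it comes with a coefficient of size $C/M$. The three relations follow.

Let $A_1=A^a(\phi_1)$, $A_2=A^b(\phi_2)$, and $Y_i=A_i^*-A_i$. Then $Y_i^*=-Y_i$, $Y_1=Y^a(\nabla\phi_1)$, and $Y_2=Y^b(\nabla\phi_2)$. By \eqref{calculus}, the commutators $[A_i,A_i^*]=[A_i,Y_i]$ and $[Y_2,Y_1]$ have norm at most $C$. For every vector $\Xi$ we thus have $\|A_i^*\Xi\|^2\leq\|A_i\Xi\|^2+C\|\Xi\|^2$, and hence
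\[
\|Y_i\Xi\|\leq2\|A_i\Xi\|+C\|\Xi\| .
\]
We choose $\Xi=\Psi$, and then $\Xi=Y_i\Psi$, for which $A_i\Xi\approx[A_i,Y_i]\Psi$. This gives $\|Y_i\Psi\|\leq C$ and $\|Y_i^2\Psi\|\leq C$. The identity
\[
\|Y_2Y_1\Psi\|^2=\langle Y_1^2\Psi,Y_2^2\Psi\rangle+\langle Y_2Y_1\Psi,[Y_2,Y_1]\Psi\rangle-\langle Y_1\Psi,[Y_2,Y_1]Y_2\Psi\rangle
\]
then shows that $\|Y_2Y_1\Psi\|\leq C$.

Now let $\Xi=A_2^*A_1^*\Psi$ and $D=[A_2,Y_1]$. We have $\Xi\approx D\Psi+Y_2Y_1\Psi$, and
\[
\langle\Xi,D\Psi\rangle=\langle\Psi,A_1A_2D\,\Psi\rangle\approx\langle\Psi,[A_1,[A_2,D]]\,\Psi\rangle .
\]
Using \eqref{calculus} twice, we find that $[A_2,D]=Y^a(\phi_2^2\nabla\phi_1)+\caO$. The first term has the same index $a$ as $A_1$, so that $[A_1,[A_2,D]]=\caO$. We have obtained $\|\Xi\|^2\leq C+C\|\Xi\|$.
\end{proof}

\begin{lemma}
\label{lem contr}
Given $\epsilon>0$, the following holds if $w$ is large enough, depending on $\epsilon$ and $C_0$. For every vector operator $X$ supported in $B_r$,
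\[
\|P_rXP_r\|\leq\epsilon\,\|X\| .
\]
\end{lemma}

\begin{proof}
Let $f(v)=F(v_1)F(v_2)$, where $F$ equals 1 on $[-2r,2r]$, vanishes outside $[-3r,3r]$, and interpolates linearly in between. We shall approximate $A(f)^*\Psi$ by states with two spin waves that are located away from $B_r$.

Let $n$ be an integer, to be chosen later. We assume that $w\geq16^{n+2}$, and we consider the scales $M_l=16^lw$, $1\leq l\leq n$. Let $M$ be one of them; it divides $r$, and $M\leq r/256$. For $u\in M\bbZ^2\cap B_{5r}$, let
\[
\chi_u(v)=\Bigl(1-\frac{|v_1-u_1|}M\Bigr)_+\Bigl(1-\frac{|v_2-u_2|}M\Bigr)_+ .
\]
On $B_{5r}$ we have
\begin{equation}
\label{partition}
\sum_u\chi_u=1,\qquad\sum_uf(u)\chi_u=f .
\end{equation}
Let $\phi_u(v)=(f(v)-f(u))\min\{1,(5-|v-u|/M)_+\}$, with $|\cdot|$ the sup-norm. We introduce the vector operators
\begin{equation}
T^c_{M,u}=\frac\ii2\sum_{a,b}\varepsilon_{abc}\,A^a(\chi_u)A^b(\phi_u),\qquad T_M=\sum_uT_{M,u}.
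\end{equation}
The operator $T_{M,u}$ is supported in $B_{6M}(u)$, and it vanishes unless $2r-5M\leq|u|\leq3r+5M$. In particular, $T_M$ commutes with $X$.

Lemma \ref{lem two} applies to $\chi_u$ and $\frac rM\phi_u$, and it gives $\|(T^c_{M,u})^*\Psi\|\leq CM/r$. If $|u-u'|>12M$, then $T^c_{M,u}$ commutes with $(T^c_{M,u'})^*$, so that $\langle(T^c_{M,u})^*\Psi,(T^c_{M,u'})^*\Psi\rangle\approx0$. There are at most $C(r/M)^2$ points $u$. Hence
\begin{equation}
\label{T bound}
\|(T^c_M)^*\Psi\|\leq C .
\end{equation}

The key observation is the following identity. If $Z$ is a vector operator whose support lies in $B_{4r}$ and has diameter at most $M$, then
\begin{equation}
\label{key}
\frac\ii2\sum_u\sum_{a,b,c}\varepsilon_{abc}\,\bigl[A^a(\chi_u),[A^b(\phi_u),Z^c]\bigr]=\sum_c[A^c(f),Z^c].
\end{equation}
To prove it, we note that $A^b(\phi_u)$ can be replaced by $A^b(f)-f(u)Q^b$ in each term. Indeed, if the distance between $B_M(u)$ and $\supp Z$ exceeds $3(w+1)$, the term vanishes both before and after the replacement. Otherwise the $(w+1)$-neighborhood of $\supp Z$ lies in $B_{4M}(u)$, where $\phi_u=f-f(u)$. By \eqref{partition}, the left side of \eqref{key} is then equal to
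\[
\frac\ii2\sum_{a,b,c}\varepsilon_{abc}\Bigl(\bigl[Q^a,[A^b(f),Z^c]\bigr]-\bigl[A^a(f),[Q^b,Z^c]\bigr]\Bigr).
\]
The first part has the form $\sum_a[Q^a,U^a]$ with $U$ a vector operator, so it is zero. In the second part we use $\sum_{b,c}\varepsilon_{abc}[Q^b,Z^c]=2\ii Z^a$, and we obtain \eqref{key}.

We take the expectation of \eqref{key} in $\Psi$. Only the terms in which $Z^c$ stands on the far right survive, so that
\begin{equation}
\label{orth}
\sum_c\bigl\langle(T^c_M)^*\Psi-A^c(f)^*\Psi,\;Z^c\Psi\bigr\rangle\approx0 .
\end{equation}
Since \eqref{key} is linear in $Z$, it holds for sums of operators with small supports. For $M=M_l$, we may thus take $Z=A(f)^*$, or $Z=T_{M_k}^*$ with $k<l$. Consider the following vectors in the direct sum of three copies of the Hilbert space:
\[
\xi_0=\bigl(A^c(f)^*\Psi\bigr)_{c=1,2,3},\qquad\xi_l=\bigl((T^c_{M_l})^*\Psi\bigr)_{c=1,2,3}.
\]
Eq.\ \eqref{orth} states that $\langle\xi_l-\xi_0,\xi_k\rangle\approx0$ for $0\leq k<l$. The vectors $\xi_l-\xi_0$ are therefore almost orthogonal to each other, and $\|\xi_l-\xi_0\|^2\approx\|\xi_l\|^2-\|\xi_0\|^2\leq C$ by \eqref{T bound}. It follows that
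\begin{equation}
\label{average}
\Bigl\|\xi_0-\frac1n\sum_{l=1}^n\xi_l\Bigr\|^2\leq\frac Cn+Cr^{-8}.
\end{equation}

Let $\|X\|=1$, and let $\Psi'$ be another unit vector in the range of $P_r$. We have $\ii X^1=[Q^2,X^3]=[A^2(f),X^3]$. Using \eqref{errors} for $\Psi'$, we get
\[
\ii\langle\Psi,X^1\Psi'\rangle\approx\langle A^2(f)^*\Psi,X^3\Psi'\rangle,\qquad\langle(T^2_{M_l})^*\Psi,X^3\Psi'\rangle=\langle\Psi,X^3T^2_{M_l}\Psi'\rangle\approx0 .
\]
By \eqref{average}, $|\langle\Psi,X^1\Psi'\rangle|\leq Cn^{-1/2}+Cr^{-4}$. The same bound holds for $X^2$ and $X^3$. We choose first $n$, and then $w$, large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm decay}]
Let $\|X\|=\|Y\|=1$ and $r_l=4^lw^2$, so that $r_s=w^4$. We define $X_0=X$ and $X_{l+1}=P_{r_l}X_lP_{r_l}$ for $0\leq l<s$. By induction, $X_l$ is a vector operator supported in $B_{r_l}$, and $\|X_l\|\leq\epsilon^l$ by Lemma \ref{lem contr}. From \eqref{almost},
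\[
\|(1-P_{r_l})\Omega\|^2\leq r_l^{40}\,\langle\Omega,\caN_{r_l}\Omega\rangle\leq Cw^{168}\e{-2w}.
\]
Since $Y$ commutes with $P_{r_l}$, we have $|\langle\Omega,(X^a_l-X^a_{l+1})Y\Omega\rangle|\leq2\|(1-P_{r_l})\Omega\|$. Consequently $|\langle\Omega,X^aY\Omega\rangle|\leq\epsilon^s+Csw^{84}\e{-w}$, which is at most $2\epsilon^s$ for large $s$.
\end{proof}

\section{Short-time expansions}
\label{sec exp}

We return to the Hamiltonian \eqref{def H}, and we construct a vector $\Omega$ to which Theorem \ref{thm decay} applies. The starting point is reflection positivity between the two legs \cite{DLS}, in the matrix form used by Kennedy, Lieb, and Shastry \cite{KLS}. It expresses the partition function as the squared norm of a vector on the space-time lattice. The Ward identities are then obtained by trading operators on bonds for operators on sites, as is done for injective tensor network states \cite{PVWC}. The main work is to show that this can be done locally.

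Constants may now depend on $S,W,J,K$, but never on $L$ or $N$. They are independent of the time step $\tau\in(0,1)$ until it is fixed in Section \ref{sec Ward}.

\subsection{The partition function as a norm}

Let $h=\sum_{\{x,y\}\subset\Lambda}J_{xy}\vec S_x\cdot\vec S_y$ be the Hamiltonian of one leg. Let $\caP_x$ be the space of $(2S+1)\times(2S+1)$ matrices, and $\caP=\otimes_{x\in\Lambda}\caP_x$. We denote by $\sfL^a_x$ and $\sfR^a_x$ the left and right multiplications by $S^a_x$ on $\caP$. Both $\sfL_x$ and $-\sfR_x$ are spin-$S$ operators, and we can identify $\caP$ with the state space of the ladder in such a way that $\vec S_x=\sfL_x$ and $\vec S_{x'}=-\sfR_x$. Then $H$ acts on a matrix $M$ as
\[
HM=hM+Mh-\sum_{x,a}K_x\,S^a_xMS^a_x .
\]
The Dyson expansion in the last term gives
\begin{equation}
\label{Dyson}
\e{-\tau H}M=\int\e{-\tau h}V_\omega\,M\,V_\omega^\dagger\e{-\tau h}\dd\nu(\omega),\qquad V_\omega=S^{a_k}_{x_k}(t_k)\cdots S^{a_1}_{x_1}(t_1).
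\end{equation}
Here $O(t)=\e{th}O\e{-th}$, and $\dagger$ is the adjoint of matrices. The integral stands for the sum over $k\geq0$, $x_1,\dots,x_k$, and $a_1,\dots,a_k$, together with the integral over $0<t_1<\dots<t_k<\tau$ with the measure $\prod_iK_{x_i}\dd t_i$. It is essential that $\nu$ is a \textit{positive} measure.

We now equip $\caP$ with an inner product that is adapted to $\nu$. Under conjugation by SU(2), $\caP_x$ splits into irreducible components of spin $\ell=0,1,\dots,2S$, each occurring once. By Schur's lemma, there are numbers $c_{x,\ell}$ such that
\[
\sum_{k\geq0}\frac{(\tau K_x)^k}{k!}\sum_{a_1,\dots,a_k}\bigl|\Tr M^\dagger S^{a_k}\cdots S^{a_1}\bigr|^2=\sum_\ell c_{x,\ell}\Tr M_\ell^\dagger M_\ell ,
\]
where $M_\ell$ is the component of spin $\ell$ of $M\in\caP_x$. Products of fewer than $\ell$ spin matrices have no component of spin $\ell$, while $(S^+)^\ell$ is a nonzero element of this component. Hence $C^{-1}\tau^\ell\leq c_{x,\ell}\leq C\tau^\ell$. From now on, $\caP_x$ carries the inner product
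\begin{equation}
\langle M,M'\rangle=\sum_\ell c_{x,\ell}^{-1}\Tr M_\ell^\dagger M'_\ell ,
\end{equation}
and $\caP$ carries the product of these. All norms, and the adjoint $*$, refer to this choice.

The operators $q^a_x=\sfL^a_x-\sfR^a_x$ are self-adjoint generators of a representation of SU(2). Multiplication by $S^a$ changes $\ell$ by at most 1, so that
\begin{equation}
\label{norms}
\|q^a_x\|\leq2S,\qquad\|\sfL^a_x\|,\ \|\sfR^a_x\|\leq C\tau^{-1/2}.
\end{equation}
The map $\caD:M\mapsto[h,M]$ can be written as
\begin{equation}
\label{def D}
\caD=\sum_{\{x,y\}}J_{xy}\sum_a\bigl(q^a_x\,\sfL^a_y+\sfR^a_x\,q^a_y\bigr).
\end{equation}
Each of its terms has norm at most $C\tau^{-1/2}$, rather than $C\tau^{-1}$. The terms of $\tau\caD$ are thus small when $\tau$ is small, whatever the ratio $J/K$.

We define a positive operator on $\caP$ by
\begin{equation}
\caM=\int|V_\omega\rangle\langle V_\omega|\,\dd\nu(\omega).
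\end{equation}
The inner product was chosen so that $\caM=1$ when all $J_{xy}$ vanish. We define $\Omega_0\in\caP^{\otimes N}$ by
\begin{equation}
\label{def Omega0}
\langle\Omega_0,M_1\otimes\dots\otimes M_N\rangle=\Tr\bigl(\e{-\tau h}M_N\cdots\e{-\tau h}M_1\bigr).
\end{equation}
The map $M\mapsto UMU'^\dagger$ has trace $\Tr U\;\overline{\Tr U'}$. It follows from \eqref{Dyson} that
\begin{equation}
\label{norm}
\Tr\e{-N\tau H}=\langle\Omega_0,\caM^{\otimes N}\Omega_0\rangle .
\end{equation}

\subsection{Polymer expansion and factorization}

For an interval $I\subset\{1,\dots,L\}$, let $\caM_I$ be the operator $\caM$ of the system that consists of the columns in $I$. We set $\caM_\emptyset=1$. Operators that commute with $\sum_xq_x$ are called invariant.

\begin{lemma}
\label{lem polymer}
There are self-adjoint invariant operators $\Phi_I$, supported on the intervals $I$, such that $\|\Phi_I\|\leq(C\tau^{1/4})^{|I|}$ and
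\[
\caM_{[1,n]}=\caM_{[1,n-1]}+\sum_{k=1}^n\caM_{[1,n-k]}\,\Phi_{[n-k+1,n]} .
\]
\end{lemma}

\begin{proof}
Let us multiply the couplings $J_{xy}$ inside $I$ by complex numbers $z_{xy}$, with $|z_{xy}|\leq\tau^{-1/2}$. By \eqref{def D}, the corresponding operator $\caD$ has norm at most $C|I|/\tau$. We have
\[
V_\omega(z)=\e{t_k\caD}\sfL^{a_k}_{x_k}\e{-(t_k-t_{k-1})\caD}\sfL^{a_{k-1}}_{x_{k-1}}\cdots\e{-(t_2-t_1)\caD}\sfL^{a_1}_{x_1}\,\mathbf 1,
\]
and the unit matrix $\mathbf 1$ has norm at most 1 in $\caP$, because $c_{x,0}\geq2S+1$. Hence $\|V_\omega(z)\|\leq\e{C|I|}(C\tau^{-1/2})^k$. The configurations with $k$ points have $\nu$-measure at most $(C\tau|I|)^k/k!$. The function
\[
\caM_I(z)=\int|V_\omega(z)\rangle\langle V_\omega(\bar z)|\,\dd\nu(\omega)
\]
is therefore holomorphic in $z$, and $\|\caM_I(z)\|\leq C^{|I|}$.

For a single column, let $\Phi_{\{i\}}=\caM_{\{i\}}-1$. We take all $z_{xy}$ equal, and the Schwarz lemma gives $\|\Phi_{\{i\}}\|\leq C\tau^{1/2}$.

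For longer intervals, we take $z_{xy}=1$ within the columns, and $z_{xy}=z_i$ between the columns $i$ and $i+1$. Let $\delta_i$ denote the difference between the values of a function at $z_i=1$ and at $z_i=0$. For $I=[i,n]$ with $i<n$, let $\Phi_I=\delta_i\cdots\delta_{n-1}\caM_I$. The Schwarz lemma, applied to each variable, gives $\|\Phi_I\|\leq C^{|I|}(2\tau^{1/2})^{|I|-1}$, and $|I|-1\geq|I|/2$.

When $z_i=0$, the operator $\caM_{[1,n]}$ is the product of $\caM_{[1,i]}$ and $\caM_{[i+1,n]}$. The formula in the lemma is then the telescopic sum
\[
\caM_{[1,n]}=\caM_{[1,n]}\big|_{z_{n-1}=0}+\delta_{n-1}\caM_{[1,n]}\big|_{z_{n-2}=0}+\dots+\delta_1\cdots\delta_{n-1}\caM_{[1,n]},
\]
where the remaining variables are equal to 1.
\end{proof}

The $\Phi_I$ do not commute, so we do not attempt to take the logarithm of $\caM$. We factorize it column by column instead.

\begin{lemma}
\label{lem factor}
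Let $\theta>0$ be smaller than a suitable universal constant, and assume that $\|\Phi_I\|\leq\theta^{2|I|}$ for all $I$. Then $\caM=\Gamma\Gamma^*$, where $\Gamma$ is invertible and invariant. If $O$ is supported on an interval $I$, then
\[
\|\Gamma^{-1}O\,\Gamma\|\leq C4^{|I|}\|O\|,\qquad\bigl\|[\Gamma^{-1}O\,\Gamma,U]\bigr\|\leq C4^{|I|}(5\theta)^r\|O\| ,
\]
for every integer $r\geq0$ and every unitary $U$ that is supported on one side of $I$, at distance greater than $r$.
\end{lemma}

\begin{proof}
We define positive operators $\gamma_n$, supported on $[1,n]$, by the recursion
\begin{equation}
\label{recursion}
\gamma_n^2=1+\sum_{k=1}^ng_{n,k}\,\Phi_{[n-k+1,n]}\,g_{n,k}^*,\qquad g_{n,k}=\gamma_{n-1}^{-1}\cdots\gamma_{n-k+1}^{-1},
\end{equation}
with $g_{n,1}=1$. By induction, $\|\gamma_n^2-1\|\leq\sum_k4^{k-1}\theta^{2k}\leq\frac12$, so $\gamma_n$ is well defined and $\|\gamma_n^{\pm1}\|\leq2$. It is clearly invariant. Let $\Gamma_n=\gamma_1\cdots\gamma_n$. We have $\Gamma_{n-1}g_{n,k}=\Gamma_{n-k}$, which commutes with $\Phi_{[n-k+1,n]}$. Multiplying \eqref{recursion} by $\Gamma_{n-1}$ and $\Gamma_{n-1}^*$, we see that $\Gamma_n\Gamma_n^*$ obeys the recursion of Lemma \ref{lem polymer}. So $\caM=\Gamma\Gamma^*$ with $\Gamma=\Gamma_L$.

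Next, let $U$ be a unitary supported on $[1,l]$. We show by induction on $n>l$ that
\begin{equation}
\label{gamma local}
\|U\gamma_n^{\pm1}U^*-\gamma_n^{\pm1}\|\leq\theta^{n-l}.
\end{equation}
Consider the change of the $k$th term in \eqref{recursion} under conjugation by $U$. If $k>n-l$, it is at most $(4\theta^2)^k$. If $k\leq n-l$, then $U$ commutes with $\Phi_{[n-k+1,n]}$, and each of the other $2k-2$ factors changes by at most $\theta^{n-k+1-l}$. The change of the term is then at most $k4^k\theta^{k+1}\theta^{n-l}$. Altogether, $\gamma_n^2$ changes by at most $C\theta^2\theta^{n-l}$, with $C$ universal. The power series show that the maps $Z\mapsto Z^{\pm1/2}$ have Lipschitz constant at most 2 on the ball $\|Z-1\|\leq\frac12$. This proves \eqref{gamma local}. Averaging over $U$, we see that $\gamma_n$ is within $\theta^{n-l}$ of an operator supported on $[l+1,n]$. Hence
\begin{equation}
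\label{gamma comm}
\|[Z,\gamma_n]\|\leq2\theta^{n-l}\|Z\|\qquad\text{if $Z$ is supported on }[1,l].
\end{equation}

Let $I=[i,i']$. For $n\geq i'$, let
\[
O_n=\Gamma_n^{-1}O\,\Gamma_n=(\gamma_i\cdots\gamma_n)^{-1}O\,(\gamma_i\cdots\gamma_n),
\]
which is supported on $[1,n]$. Let $d_{i'}=\|O_{i'}\|\leq4^{|I|}\|O\|$, and $d_n=\|O_n-O_{n-1}\|$ for $n>i'$. We have $O_n-O_{n-1}=\gamma_n^{-1}[O_{n-1},\gamma_n]$. Writing $O_{n-1}$ as a telescopic sum and using \eqref{gamma comm}, we get $d_n\leq4\sum_{l=i'}^{n-1}\theta^{n-l}d_l$. By induction, $d_n\leq(5\theta)^{n-i'}d_{i'}$. This gives the first bound.

It also shows that, for the second bound, we may replace $O_L$ by $O_n$ with $n=\min(i'+r,L)$. If $U$ lies to the right of $I$, it commutes with $O_n$. If it lies to the left, \eqref{gamma local} gives $\|[O_n,U]\|\leq C4^{|I|+r}\theta^r\|O\|$.
\end{proof}

\subsection{Ward identities and decay of spin correlations}
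\label{sec Ward}

Let $\vec S_i=\sum_{x\in\Lambda_i}\vec S_x$, and define $\sfL_i,\sfR_i,q_i$ in the same way. The left multiplication by $\vec S_i(\tau)$ is $\e{\tau\caD}\sfL_i\e{-\tau\caD}$. Its expansion in multiple commutators has the form $\sum_{k\geq0}O_k$, where $O_k$ is supported on $[i-k,i+k]$. We group the terms of $\caD$ according to pairs of adjacent columns. At most $2l$ groups contribute to the $l$th commutator, so that $\|O_k\|\leq(C\tau^{1/2})^k\|\sfL_i\|$.

We now fix $\tau$ so small that $C\tau^{1/2}\leq\frac1{100}$ in this bound, and that Lemma \ref{lem factor} applies with $5\theta\leq1/{\rm e}$. Constants may depend on $\tau$ from now on.

Let us say that an operator $Z$ on $\caP$ is \textit{localized at} $i$ if $\|Z\|\leq C$, and if $\|[Z,U]\|\leq C\e{-r}$ for all $r$ and all unitaries $U$ supported on one side of $i$, at distance greater than $r$. Let $Z^{(r)}$ be the normalized partial trace of such an operator over the columns outside $[i-r,i+r]$. It is an average over unitaries on the left and on the right, so that
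\begin{equation}
\label{truncation}
\|Z-Z^{(r)}\|\leq C\e{-r}.
\end{equation}
If $Z$ is a vector operator, so is $Z^{(r)}$. By Lemma \ref{lem factor}, applied to each $O_k$ and to $\sfR_i$, the vector operators
\begin{equation}
\alpha_i=\Gamma^{-1}\e{\tau\caD}\sfL_i\e{-\tau\caD}\Gamma,\qquad\rho_i=\Gamma^{-1}\sfR_i\,\Gamma
\end{equation}
are localized at $i$. The same is true of $\Gamma^{-1}\sfR_x\Gamma$ for $x\in\Lambda_i$.

We regard $\caP^{\otimes N}$ as a system on the cylinder $\bbZ\times(\bbZ/N\bbZ)$. The site $(i,m)$ is the column $i$ of the $m$th factor, with generators $q_{i,m}$, and the sites with $i\notin[1,L]$ are trivial. A second index $m$ indicates the factor on which an operator acts. By \eqref{norm},
\begin{equation}
\Omega=\bigl(\Tr\e{-N\tau H}\bigr)^{-1/2}\,(\Gamma^*)^{\otimes N}\,\Omega_0
\end{equation}
is a unit vector.

\begin{lemma}
\label{lem Ward}
The vector $\Omega$ satisfies \eqref{currents} and \eqref{Ward}, with a constant $C_0$ that depends only on $S,W,J,K$.
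\end{lemma}

\begin{proof}
We have $S^a_i\e{-\tau h}=\e{-\tau h}S^a_i(\tau)$. In the trace \eqref{def Omega0}, multiplying $M_{m+1}$ on the right by $S^a_i$ is thus the same as multiplying $M_m$ on the left by $S^a_i(\tau)$. In terms of $\Omega$, this reads
\begin{equation}
\label{relation}
\bigl(\alpha^a_{i,m}-\rho^a_{i,m+1}\bigr)^*\,\Omega=0 .
\end{equation}
The total spin commutes with $h$, and $\Gamma$ is invariant. Therefore $\sum_i(\alpha_i-\rho_i)=\sum_iq_i$. The operators $b_i=(\alpha_i-\rho_i)^*-q_i$ then add up to zero, and we can define
\[
j_i=\sum_{l>i}b_l=-\sum_{l\leq i}b_l .
\]
Each $b_l$ is localized at $l$. The first expression bounds the commutator of $j_i$ with unitaries on the left of $i$, and the second one does so for unitaries on the right. It remains to bound the norm. The second expression also shows that $\|[j_i,U]\|\leq C$ for unitaries $U$ on the column $i$ itself. So $j_i$ is within $C$ of its normalized trace, which is zero for a vector operator. Thus $j_i$ is localized at $i$.

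We have $b_i=j_{i-1}-j_i$ and $j_0=j_L=0$. Summation by parts gives
\begin{multline*}
\sum_{i,m}f(i,m)\bigl(\alpha_{i,m}-\rho_{i,m+1}\bigr)^*=\sum_{i,m}f(i,m)\,q_{i,m}\\
+\sum_{i,m}\bigl(f(i+1,m)-f(i,m)\bigr)\,j_{i,m}+\sum_{i,m}\bigl(f(i,m)-f(i,m-1)\bigr)\,\rho^*_{i,m}.
\end{multline*}
By \eqref{relation}, this operator annihilates $\Omega$. If $Z$ is the operator $j_{i,m}$ or $\rho^*_{i,m}$ that is attached to the edge $e$, we set $j_{e,1}=Z^{(1)}$ and $j_{e,k}=Z^{(k)}-Z^{(k-1)}$ for $k\geq2$. We obtain \eqref{Ward}, and \eqref{currents} follows from \eqref{truncation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ladder decay}]
Let $u\in\Lambda$. If $\e{-\tau H}$ is multiplied on the right by $S^3_u$, the factor $V_\omega$ in \eqref{Dyson} becomes $\sfR^3_uV_\omega$. If it is multiplied by $S^3_{u'}$, the factor $V_\omega^\dagger$ becomes $-(\sfR^3_uV_\omega)^\dagger$. In \eqref{norm}, the corresponding factor $\caM=\Gamma\Gamma^*$ is then replaced by
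\[
\sfR^3_u\,\caM=\Gamma\,(\Gamma^{-1}\sfR^3_u\Gamma)\,\Gamma^*\qquad\text{or}\qquad-\caM\,(\sfR^3_u)^*=-\Gamma\,(\Gamma^{-1}\sfR^3_u\Gamma)^*\,\Gamma^*,
\]
respectively. It follows that
\begin{equation}
\label{correlation}
\frac{\Tr\e{-(N-m)\tau H}S^3_x\e{-m\tau H}S^3_y}{\Tr\e{-N\tau H}}=\pm\langle\Omega,X^3Y^3\,\Omega\rangle ,
\end{equation}
where $X$ and $Y$ are vector operators that are localized at the columns of $x$ and $y$, in some order, and that act on factors at distance $m$.

Let $d=\max(m,|i-i'|)$ and $\epsilon=2^{-4p}$. The correlation is bounded by $S^2$, so we can assume that $d$ is large. We choose $w=2^s$ such that $2w^4\leq d<32w^4$. By \eqref{truncation}, replacing $X$ and $Y$ by $X^{(w^2)}$ and $Y^{(w^2)}$ changes \eqref{correlation} by at most $C\e{-w^2}$. For $N$ large enough, Lemma \ref{lem Ward} allows us to apply Theorem \ref{thm decay}, with the origin at the point where $X$ is localized. The absolute value of \eqref{correlation} is then at most
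\[
C\epsilon^s+C\e{-w^2}=Cw^{-4p}+C\e{-w^2}\leq C_p\,d^{-p}.
\]
As $N\to\infty$, the left side of \eqref{correlation} converges to $\langle S^3_x\e{-m\tau(H-E_0)}S^3_y\rangle_0$.
\end{proof}

\end{document}
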